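\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\def\R{\mathbb{R}}
\def\H{\mathcal{H}}
\def\G{\mathcal{G}}
\def\d{\mathrm{d}}
\def\dive{\mathrm{div}}
\def\dist{\mathrm{dist}}
\def\Ric{\mathrm{Ric}}
\def\e{\varepsilon}
\def\p{\partial}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Removable singularities for scalar curvature]{Removable singularities for scalar curvature: H\"older metrics and the critical modulus in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask when a lower bound on scalar curvature, assumed only outside a closed set $\Sigma$, extends across $\Sigma$. For $\alpha$-H\"older metrics on an $n$-manifold we prove that it always does if and only if $\H^{n-2+\alpha}(\Sigma)=0$. We then settle the limiting case of continuous metrics that are singular along a smooth submanifold of codimension two. Such a submanifold is removable if the modulus of continuity is $o(|\log r|^{-1/2})$, and it is never removable in the class $O(|\log r|^{-1/2})$. In particular the positive mass theorem and the Geroch conjecture fail for continuous metrics with smooth singular sets of codimension two.
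\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The torus carries no metric of positive scalar curvature, and asymptotically flat manifolds of nonnegative scalar curvature have nonnegative mass \cite{GL,SY,Wit}. A much studied problem is to decide when these theorems survive if the metric $g$ is smooth, and the inequality $R(g)\ge0$ is known, only outside a closed set $\Sigma$. The answer depends both on the size of $\Sigma$ and on the regularity of $g$ across it.

When first derivatives of $g$ are controlled, the scalar curvature is a distribution and the theory is well developed, see \cite{JSZ1,JSZ2,LLS,Miao,ST}. For instance, Jiang, Sheng and Zhang remove sets with $\H^{n-1}(\Sigma)=0$ for Lipschitz metrics. At the other extreme, for merely bounded metrics, sets of dimension below $n-3+2/n$ have recently been treated in \cite{BZ,KWW,WWX}. In that class submanifolds of codimension two are not removable, because of cone angles larger than $2\pi$. Li and Mantoulidis \cite{LM} showed that this is the only obstruction among edge metrics.

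Continuous metrics lie between these two theories. They have no cone angles, and in general no distributional curvature. Lee and Tam \cite{LT} proved that sets of Minkowski dimension less than $n-2$ are removable for them. Burkhardt-Guim \cite{BG} proved a similar theorem for bounded metrics close to the Euclidean one, and asked what happens in codimension exactly two and whether Hausdorff dimension can be used instead. To our knowledge two basic questions have remained open: whether a smooth submanifold of codimension two is removable for continuous metrics, and whether H\"older continuity improves the threshold $n-2$ at all. We answer both. The following statement summarizes Section \ref{s:main}. Removability means that $g$ is a uniform limit of smooth metrics which satisfy the same lower bound everywhere, up to errors tending to zero.

\medskip
\noindent\textbf{Theorem.} \textit{Let $M$ be a closed connected manifold of dimension $n\ge3$ and let $\Sigma\subset M$ be closed.
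\begin{itemize}
\item[a)] For $\alpha\in(0,1)$, the set $\Sigma$ is removable for $C^{0,\alpha}$ metrics if and only if $\H^{n-2+\alpha}(\Sigma)=0$.
\item[b)] If $\Sigma$ is a smooth submanifold of codimension two, it is removable for metrics with modulus of continuity $o(|\log r|^{-1/2})$.
\item[c)] No nonempty such submanifold is removable for metrics with modulus $O(|\log r|^{-1/2})$. Whatever $M$ is, some metric of this class is smooth with $R\ge1$ outside $\Sigma$.
\end{itemize}}
\noindent Thus $T^3$ carries a continuous metric which has positive scalar curvature outside a circle. Likewise $\R^3$ carries a continuous metric of negative mass with $R\ge0$ outside a straight segment.

\subsection{Structure of the proof}
Our starting point is the argument of Caroccia and Ciani \cite{CC} on contact surfaces of Cheeger sets, which builds on work of Pokrovskii and of Ponce \cite{Pon}. The flux of an $\alpha$-H\"older vector field out of a cube of side $r$ gains a factor $r^\alpha$. Hence a divergence equation extends across sets that are null in a dimension raised by $\alpha$, and a rigidity theorem can then be applied. Cantor-type sources show that the exponent is sharp. For harmonic functions this balance goes back to Carleson \cite{Car}. We use the idea of \cite{CC}, but none of its statements.

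To leading order the scalar curvature is a double divergence of $g$. A ball of radius $r$ should therefore hide at most $r^{n-2+\alpha}$ of negative curvature. The quadratic terms in $R(g)$ have no meaning for a H\"older metric, so we measure this amount after running the Ricci--DeTurck flow, as in \cite{Bam,BG,LT}. The new point is to attach a separate barrier to each ball of a cover of $\Sigma$, and to evaluate it at its own time $r^2$. This gives the sufficiency in a). The necessity follows by inserting Carleson's potentials as conformal factors.

In codimension two, the negative curvature present at time $t$ is at most of order $\omega(\sqrt t)$, where $\omega$ is the modulus of continuity. This tends to zero, but the flow may amplify it at the rate $\omega(\sqrt t)/t$. We show that along a submanifold this first order amplification is itself a divergence. Only a rate $\omega(\sqrt t)^2/t$ is left, and this leads to b).

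The quadratic rate cannot be improved. For c) we wrinkle a flat disc of codimension two in $\R^n$ by Nash twists \cite{Nash}, with slope $|\log r|^{-1/2}$ at each scale $r$. The result is a very mild snowflake, in the spirit of \cite{DT}, thick enough for a positive superharmonic function to vanish on it. Used as a conformal factor, this function creates negative mass. It also contracts lengths by exactly the factor by which the twists have stretched them, so that the final metric is continuous.

\subsection{Open problems}
Table \ref{tab} collects what we prove. We do not have a characterization of the sets that are removable for all continuous metrics. We also do not know whether b) holds for Lipschitz submanifolds.

\begin{table}[h]
\small
\begin{tabular}{|l|l|l|}
\hline
\textbf{Regularity of $g$} & \textbf{Removable sets} & \textbf{Non-removable sets}\\ \hline
H\"older--Zygmund, $0<\alpha<2$ & $\H^{n-2+\alpha}(\Sigma)=0$ & all the others\\ \hline
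modulus $o(|\log r|^{-1})$ & $\H^{n-2}$ is $\sigma$-finite on $\Sigma$ & $\dim_\H\Sigma>n-2$\\ \hline
modulus $o(|\log r|^{-1/2})$ & submanifolds of codimension two & $\dim_\H\Sigma>n-2$\\ \hline
modulus $O(|\log r|^{-1/2})$, or just $C^0$ & $\dim_\H\Sigma<n-2$ & submanifolds of codimension two\\ \hline
\end{tabular}
\medskip
\caption{Size of the singular set against regularity of the metric.}\label{tab}
\end{table}

\subsection{Plan of the paper}
Section \ref{s:not} fixes the terminology and Section \ref{s:main} states the results. Section \ref{s:rem} contains the covering argument. Submanifolds are removed in Section \ref{s:sub}, and the examples are built in Section \ref{s:ex}. The Appendix proves an estimate for the flow.

\section{Notation and preliminaries}\label{s:not}

\subsection{General notation}
Throughout, $M$ is a closed connected smooth manifold of dimension $n\ge3$ and $\delta$ is the Euclidean metric. We write $X=(x,y)\in\R^2\times\R^{n-2}$ and
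\[
P=\{x=0\},\qquad D=\{x=0,\ |y|\le1\}.
\]
The corresponding blocks of a matrix $k$ are $k^{xx},k^{xy},k^{yx},k^{yy}$, extended by zero when convenient. With $a_n=4(n-1)/(n-2)$,
\begin{equation}\label{conf}
R(u^{\frac4{n-2}}g)=u^{-\frac{n+2}{n-2}}\big(-a_n\Delta_gu+R(g)u\big).
\end{equation}

\subsection{Classes of metrics}
Fix a finite atlas of convex, relatively compact charts. For a continuous metric $g$ set
\[
\omega_g(r)=r+\sup\{|g(X)-g(X')| : |X-X'|\le r\},
\]
the supremum being taken over all charts. Let $\G_o$ and $\G_O$ be the classes of metrics with $\omega_g(r)=o(|\log r|^{-1/2})$ and $\omega_g(r)=O(|\log r|^{-1/2})$ as $r\to0$. For $0<\alpha<2$, let $\Lambda^\alpha$ be the class of continuous metrics with
\[
|g(X+Z)+g(X-Z)-2g(X)|\le C|Z|^\alpha .
\]
This is $C^{0,\alpha}$ for $\alpha<1$, the Zygmund class for $\alpha=1$, and $C^{1,\alpha-1}$ for $\alpha>1$. All these classes are invariant under diffeomorphisms.

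A nondecreasing function $\omega$ on $(0,1]$, with $\omega(r)\ge r^2$ and $\omega(0^+)=0$, is \emph{admissible} for $g$ if for every small $r$ there is a smooth metric $\bar g$ with
\begin{equation}\label{adm}
|g-\bar g|+r^2\big(|\nabla\bar g|^2+|\nabla^2\bar g|\big)+r^3|\nabla^3\bar g|\le C\omega(r).
\end{equation}
Mollification at scale $r$ shows that $\omega_g$ is admissible, and in this case also $r|\nabla\bar g|\le C\omega_g(r)$. Mollifying twice with an even kernel shows that $r^\alpha$ is admissible for $g\in\Lambda^\alpha$; for the gradient term one uses $\Lambda^\alpha\subset C^{0,\alpha/2}$.

\begin{definition}
Let $\G$ be a class of continuous metrics and let $\Sigma\subset M$ be closed.

We call $\Sigma$ \emph{removable} for $\G$ if the following holds. Whenever $\kappa\in C^0(M)$, and $g\in\G$ is smooth with $R(g)\ge\kappa$ on $M\setminus\Sigma$, there are smooth metrics $g_i$ with $R(g_i)\ge\kappa-1/i$ on $M$ which converge to $g$ in $C^0(M)$ and in $C^\infty_{loc}(M\setminus\Sigma)$.

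We call $\Sigma$ \emph{flexible} for $\G$ if, for every smooth metric $g_0$ and all $K,\e>0$, there are a diffeomorphism $\Theta$ of $M$ and a metric $g\in\G$ with $|g-g_0|_{g_0}<\e$ which is smooth with $R(g)\ge K$ outside $\Theta(\Sigma)$.
\end{definition}

\begin{remark}
A flexible set is not removable. Otherwise $g_0$ would be a uniform limit of smooth metrics with $R\ge K-1$. By Gromov's theorem \cite{Gro,Bam} this forces $R(g_0)\ge K-1$, which is absurd for large $K$. Note also that $\Theta^*g$ has $R\ge K$ outside $\Sigma$ itself.
\end{remark}

\subsection{The Ricci--DeTurck flow}\label{s:flow}
Let $h$ be a smooth metric with connection $\nabla$. The $h$-flow is
\begin{equation}\label{flow1}
\p_tg=-2\Ric(g)+\mathcal L_Wg,\qquad W^k=g^{ij}\big(\Gamma(g)^k_{ij}-\Gamma(h)^k_{ij}\big).
\end{equation}
Put $L=g^{ij}\nabla_i\nabla_j$. On functions $L=\Delta_g+W^i\p_i$, and (see \cite{Shi,Sim})
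\begin{gather}
\p_tg=Lg+g^{-1}*g*\mathrm{Rm}(h)+g^{-1}*g^{-1}*\nabla g*\nabla g,\label{flow2}\\
(\p_t-L)R=2|\Ric|^2,\qquad \p_t\,\d V=(-R+\dive_gW)\,\d V.\label{flow3}
\end{gather}
We use the following result of Simon \cite[Theorem 5.2]{Sim}, in the form of \cite[Section 2]{LT}. Let $g$ be continuous on $M$ and smooth outside $\Sigma$. There are smooth metrics $h$, arbitrarily close to $g$ in $C^0$, for which the $h$-flow has a smooth solution $g(t)$, $0<t\le t_0$, such that $|\nabla^lg(t)|\le C_lt^{-l/2}$ for all $l$, and $g(t)\to g$ in $C^0(M)$ and in $C^\infty_{loc}(M\setminus\Sigma)$ as $t\to0$. We take $g$, $h$ and $g(t)$ within a factor $1.001$ of each other, and we decrease $t_0$ freely. The next lemma is proved in the Appendix.

\begin{lemma}\label{l:decay}
If $\omega$ is admissible for $g$, then
\[
|\nabla g(t)|^2+|\nabla^2g(t)|+|\p_tg(t)|+|\mathrm{Rm}(g(t))|\le C\,\omega(\sqrt t)/t .
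\]
Moreover $|\nabla g(t)|\le C\omega_g(\sqrt t)/\sqrt t$.
\end{lemma}

\section{Statement of the main results}\label{s:main}

\begin{theorem}[Removable sets of small measure]\label{t:A}
A closed set $\Sigma\subset M$ is removable
\begin{itemize}
\item[(i)] for $\Lambda^\alpha$, $0<\alpha<2$, if $\H^{n-2+\alpha}(\Sigma)=0$;
\item[(ii)] for the metrics with $\omega_g(r)=o(|\log r|^{-1})$, if $\Sigma$ has $\sigma$-finite $\H^{n-2}$ measure;
\item[(iii)] for all continuous metrics, if $\dim_\H\Sigma<n-2$.
\end{itemize}
\end{theorem}

For Lipschitz metrics, which belong to $\Lambda^1$, statement (i) is due to \cite{JSZ1,JSZ2}. Statement (iii) is the theorem of \cite{LT} with Hausdorff dimension in place of Minkowski dimension.

\begin{theorem}[Submanifolds of codimension two]\label{t:B}
Every smooth closed submanifold $\Sigma\subset M$ of codimension two is removable for $\G_o$.
\end{theorem}

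\begin{theorem}[Sharpness]\label{t:C}
\leavevmode
\begin{itemize}
\item[(i)] If $0<\alpha<2$, every closed set with $\H^{n-2+\alpha}(\Sigma)>0$ is flexible for $\Lambda^\alpha$.
\item[(ii)] For every $\e>0$ there is a metric $g$ on $\R^n$, with $|g-\delta|\le\e$ and with modulus of continuity $O(|\log r|^{-1/2})$, which is smooth with $R(g)\ge0$ outside $D$ and has negative mass. Outside a compact set, $g=\varphi^{4/(n-2)}\delta$ with $\varphi$ harmonic and $\varphi\to1$ at infinity.
\item[(iii)] Every closed set containing a smooth embedded $(n-2)$-disc is flexible for $\G_O$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
Suppose that $g$ and the compact set $\Sigma$ satisfy, near $\Sigma$, one of the hypotheses of Theorems \ref{t:A} and \ref{t:B}, and that $g$ is smooth with $R(g)\ge0$ outside $\Sigma$.
\begin{itemize}
\item[(i)] If the manifold is closed and has no smooth metric of positive scalar curvature, then $g$ is Ricci flat outside $\Sigma$.
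\item[(ii)] If $g$ is complete and asymptotically flat, on a manifold for which the smooth positive mass theorem holds (see \cite{BW,SY,Wit}), then its mass is nonnegative.
\end{itemize}
\end{corollary}

\section{Removable singularities: a covering argument along the flow}\label{s:rem}

Let $g$ be continuous, and smooth with $R(g)\ge\kappa$ outside $\Sigma$. Let $\omega$ be admissible for $g$. Approximating $\kappa$ from below, we may assume it smooth. Put
\[
\kappa_t=\kappa-t\sup|L\kappa|,\qquad f=\big(\kappa_t-R(g(t))\big)_+ .
\]
The supremum, taken over space and time, is finite. To remove $\Sigma$ it is enough to prove that $f\equiv0$.

By \eqref{flow3} we have $(\p_t-L)(\kappa_t-R)\le0$, so $f$ is a weak subsolution. It tends to zero locally uniformly on $M\setminus\Sigma$ as $t\to0$. Lemma \ref{l:decay} provides a constant $C_*$ with
\begin{equation}\label{fbound}
f+|R|\le C_*\,\omega(\sqrt t)/t .
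\end{equation}
If $w\ge0$ is a subsolution, \eqref{flow3} gives $\frac{\d}{\d t}\int w\,\d V\le-\int Rw\,\d V$. As in \cite[Lemma 3.1]{LT}, it follows that
\begin{equation}\label{growth}
\int_Mw(t)\,\d V_{g(t)}\le\exp\Big(2C_*\int_{\sqrt s}^{\sqrt t}\frac{\omega(r)}r\,\d r\Big)\int_Mw(s)\,\d V_{g(s)},\qquad s<t .
\end{equation}

A continuous function $w\ge0$ on $M\times(0,t_1]$ is called a \emph{barrier} if, at each point where $w<f$, it is smooth in a backward parabolic neighbourhood and $(\p_t-L)w\ge0$.

\begin{lemma}\label{l:comp}
Let $w_1,\dots,w_N$ be barriers. If $\sum w_i\ge f$ on a fixed open neighbourhood of $\Sigma$ for all small $t$, then $\sum w_i\ge f$ on $M\times(0,t_1]$.
\end{lemma}

\begin{proof}
For $\e>0$ the function $u=\kappa_t-R-\sum w_i-\e(1+t)$ is negative on $M$ for small $t$. Suppose that it vanishes somewhere, and take a zero with least time. There $w_i<f$ for every $i$, and so $(\p_t-L)u\le-\e$. But at a first zero $\p_tu\ge0$ and $Lu\le0$. Hence $u<0$, and we let $\e\to0$.
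\end{proof}

Let $Z$ be a point or a closed submanifold, and let $d_Z$ be the $h$-distance from $Z$. Fix $r_0$ such that $4r_0$ is below the injectivity radius of $h$ and the normal injectivity radius of $Z$. Let $\zeta$ be smooth, with $0\le\zeta'\le1$, $\zeta(s)=s$ for $s\le r_0$, and $\zeta$ constant for $s\ge2r_0$.

\begin{lemma}\label{l:bar}
For $0<r<r_0$ and $t_1\le t_0$, the function
\[
w=C_*e^{A/5}\,\frac{\omega(\sqrt{t_1})}t\,e^{-\varrho/(5t)},\qquad\varrho=\zeta\big((d_Z-r)_+\big)^2,
\]
is a barrier on $M\times(0,t_1]$, and $w\ge f$ where $d_Z\le r$. Here $A$ is a constant independent of $r$ and $t_1$, and independent of $Z$ when $Z$ is a point.
\end{lemma}

\begin{proof}
Where $\varrho\le At$ we have $w\ge f$ by \eqref{fbound}. Where $\varrho>0$, the function $\varrho$ is smooth and $g^{ij}\p_i\varrho\,\p_j\varrho\le4.5\varrho$. Also $|\nabla^2\varrho|\le C$ there, because $|\nabla^2d_Z|\le C/d_Z$. Therefore
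\[
\frac{(\p_t-L)w}w\ge\Big(\frac15-\frac{4.5}{25}\Big)\frac\varrho{t^2}-\frac Ct ,
\]
and this is nonnegative for $\varrho>At$ if $A$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:A}]
Fix $t\le t_0$, and cover $\Sigma$ by finitely many open $h$-balls $B(p_i,r_i)$ with $r_i<\min\{r_0,\sqrt t\}$. Up to time $r_i^2$, let $w_i$ be the barrier of Lemma \ref{l:bar} with $Z=\{p_i\}$, $r=r_i$ and $t_1=r_i^2$. After that time, continue $w_i$ as the solution of $(\p_t-L)w_i=0$. Then $f\le\sum w_i$ by Lemma \ref{l:comp}. At time $r_i^2$ the integral of $w_i$ is at most $Cr_i^{n-2}\omega(r_i)$. By \eqref{growth},
\[
\int_Mf(t)\,\d V\le C\sum_i\Phi(r_i),\qquad\Phi(r)=r^{n-2}\omega(r)\exp\Big(2C_*\int_r^1\frac{\omega(s)}s\,\d s\Big),
\]
with $C$ independent of the cover.

In case (i) take $\omega=r^\alpha$, so that $\Phi(r)\le Cr^{n-2+\alpha}$. In the other cases take $\omega=\omega_g$. In case (ii) the exponential is $O(|\log r|^{1/2})$, so $\Phi(r)=o(r^{n-2})$. In case (iii), $\Phi(r)=O(r^s)$ for every $s<n-2$. In each case $\Sigma$ has countable covers by small balls with $\sum\Phi(r_i)$ arbitrarily small, and by compactness it has finite ones. Hence $f\equiv0$.
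\end{proof}

\section{Proof of Theorem \ref{t:B}: submanifolds of codimension two}\label{s:sub}

We keep the notation of Section \ref{s:rem}, and abbreviate
\[
\omega=\omega_g(\sqrt t),\qquad\mu=\omega/\sqrt t\ge1 .
\]
The hypothesis is that $\omega^2|\log t|\to0$. Apply Lemmas \ref{l:comp} and \ref{l:bar} with $Z=\Sigma$, evaluate at $t=t_1$, and let $r\to0$. This gives
\begin{equation}\label{gauss}
f\le C\,\frac\omega t\,e^{-\zeta(d_\Sigma)^2/(5t)} .
\end{equation}

\subsection{Technical tools}
Around a point of $\Sigma$ choose a coordinate ball in which $\Sigma=P$, the metrics $g(t)$ are within a factor $1.01$ of $\delta$, and $\zeta(d_\Sigma)^2\ge0.98|x|^2$. In these coordinates Lemma \ref{l:decay} gives $|\p g|+|W|\le C\mu$ and $|\p_tg|\le C\mu/\sqrt t$. Indices $a,b$ refer to the variables $y$. Let $\gamma=(g_{ab})$ be the metric induced by $g(t)$ on the planes $x=\mathrm{const}$.

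\begin{lemma}\label{l:div}
The function $v=f\sqrt{\det g/\det\gamma}$ satisfies weakly
\begin{equation}\label{veq}
\p_tv\le\p_i\big(g^{ij}\p_jv+b^iv\big)+(\p_aB^a+c)\,v,\qquad|b|+|B|\le C\mu,\quad|c|\le C\mu^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $S=\gamma^{ab}\Ric_{ab}$. Then $R-S$ is the trace of $\Ric$ on a plane of dimension two, so that
\[
2|\Ric|^2\ge(R-S)^2\ge(R-\kappa_t)(R-2S+\kappa_t).
\]
The last two terms differ by $(S-\kappa_t)^2$. Hence $(\p_t-L)f\le(R-2S+\kappa_t)f$ weakly. By \eqref{flow3}, the density $p=f\sqrt{\det g}$ satisfies
\[
\p_tp\le\p_i\big(g^{ij}\p_jp+\tilde b^ip\big)+(\kappa_t-2S)p,\qquad\tilde b^i=W^i-g^{ij}\p_j\log\sqrt{\det g}.
\]
Let $\sigma=\frac12\log\det\gamma$ and $B^a=-2\gamma^{ab}g_{bk}W^k$. The two forms \eqref{flow1} and \eqref{flow2} of the flow give, respectively,
\[
-2S=2\p_t\sigma+\p_aB^a+O(\mu^2),\qquad\p_t\sigma=g^{ij}\p_i\p_j\sigma+O(\mu^2).
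\]
Now substitute $p=e^\sigma v$, and use
\[
g^{ij}\p_i\sigma\,\p_jv=\p_j(g^{ij}\p_i\sigma\,v)-g^{ij}\p_i\p_j\sigma\,v+O(\mu^2)v .
\]
We obtain \eqref{veq} with $b^i=\tilde b^i+2g^{ij}\p_j\sigma$ and $c=2\p_t\sigma-\p_t\sigma-g^{ij}\p_i\p_j\sigma+O(\mu^2)=O(\mu^2)$.
\end{proof}

\begin{lemma}\label{l:energy}
If $\chi\ge0$ is smooth and compactly supported in the coordinate ball, then $\int\chi v\,\d X\le Ct^{1/4}$.
\end{lemma}

\begin{proof}
In this proof $\nabla$ is the Euclidean gradient. Let $\mathbf a=(g^{ij})$, $\mathbf a_0=\mathbf a(0,y,t)$ and $Q=\mathbf a_0^{xx}$. Set
\[
G=\frac{\exp\big(-Q^{-1}x\cdot x/(4t)\big)}{4\pi t\sqrt{\det Q}},\qquad z=1+\frac{|x|^2}t,\qquad\phi=\frac vG,\qquad\psi=\chi\phi,\qquad E(t)=\int\psi^2G\,\d X .
\]
By \eqref{gauss} and the choice of coordinates,
\begin{equation}\label{tail}
\phi^2G\le C\omega^2t^{-1}e^{-z/10},\qquad\text{and so}\qquad E\le C\omega^2 .
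\end{equation}
We have $|\nabla_xG|\le C|x|G/t$ and $|\nabla_yG|\le C\mu zG$. Since $G$ is the Gaussian with covariance $2tQ$, we also have $\p_tG=\dive_xY$ with $Y=(Q+t\p_tQ)\nabla_xG$. Using $|\mathbf a-\mathbf a_0|\le C\mu|x|$, we find
\begin{equation}\label{defect}
\mathbf a\nabla G-(Y,0)=\big(0,\ \mathbf a_0^{yx}\nabla_xG\big)+O(\mu zG).
\end{equation}

\smallskip\noindent\textbf{Step one:} \textit{The energy inequality.}
Testing \eqref{veq} with $\chi^2\phi$ gives
\[
\tfrac12E'\le-\int G\,\mathbf a\nabla\psi\cdot\nabla\psi-\int\psi\nabla\psi\cdot\big(\mathbf a\nabla G-(Y,0)+bG\big)+\int(\p_aB^a+c)\psi^2G+Ct^{-1/2}.
\]
The last term accounts for the derivatives of $\chi$. They contribute at most $C\int\phi^2(G+|\nabla G|+|b|G)$, which is $O(t^{-1/2})$ by \eqref{tail}. For the main term of \eqref{defect}, two integrations by parts give
\[
\int\p_{y_a}(\psi^2)\,\p_{x_i}(\mathbf a_0^{ai}G)=\int\p_{x_i}(\psi^2)\,\p_{y_a}(\mathbf a_0^{ai}G)=O\Big(\mu\int z\psi|\nabla\psi|G\Big).
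\]
Since $B$ is differentiated only in the $y$ directions,
\[
\int\p_aB^a\,\psi^2G=-\int B^a\p_a(\psi^2G)\le C\int\big(\mu\psi|\nabla\psi|+\mu^2z\psi^2\big)G .
\]
By Young's inequality we arrive at
\begin{equation}\label{en}
E'\le-\int|\nabla\psi|^2G+C\mu^2\int z^2\psi^2G+Ct^{-1/2}.
\end{equation}

\smallskip\noindent\textbf{Step two:} \textit{Removing the weight $z^2$.}
By \eqref{tail}, the region $z\ge20|\log t|$ contributes at most $Ct$ to $\int z^2\psi^2G$. For fixed $y$ let $\bar\psi=\int\psi G\,\d x$. The Gaussian inequalities
\[
\int(\psi-\bar\psi)^2G\,\d x\le Ct\int|\nabla_x\psi|^2G\,\d x,\qquad\int zu^2G\,\d x\le C\int\big(u^2+t|\nabla_xu|^2\big)G\,\d x
\]
hold on $\R^2$. The first is the Poincar\'e inequality, and the second follows from $\int\dive_x(xu^2G)\,\d x=0$. On the region $z\le20|\log t|$ we use $z^2\psi^2\le2z^2\bar\psi^2+40|\log t|\,z(\psi-\bar\psi)^2$, and conclude that
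\[
\int z^2\psi^2G\le CE+Ct|\log t|\int|\nabla\psi|^2G+Ct .
\]
Since $\mu^2t|\log t|=\omega^2|\log t|\to0$, the gradient term is absorbed in \eqref{en}. For small $t$ we are left with
\[
E'\le\frac{C\omega^2}tE+Ct^{-1/2}\le\frac E{2t|\log t|}+Ct^{-1/2}.
\]
Thus $(|\log t|^{1/2}E)'\le Ct^{-1/2}|\log t|^{1/2}$. By \eqref{tail}, $|\log t|^{1/2}E\to0$ as $t\to0$. Integrating gives $E\le Ct^{1/2}$, and the Cauchy--Schwarz inequality gives $\int\chi v\le CE^{1/2}\le Ct^{1/4}$.
\end{proof}

\subsection{Proof of Theorem \ref{t:B}}
Cover $\Sigma$ with finitely many coordinate balls. Lemma \ref{l:energy} near $\Sigma$, and \eqref{gauss} away from it, give $\int_Mf(s)\,\d V\le Cs^{1/4}$. Because $\omega_g(0^+)=0$, for fixed $t$ the exponential in \eqref{growth} is $O(s^{-1/8})$. Letting $s\to0$ we get $f(t)\equiv0$. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
(i) With $\kappa=0$ we have proved that $R(g(t))\ge0$. So $g(t)$ is Ricci flat \cite{KW}, and it converges smoothly to $g$ outside $\Sigma$.

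(ii) Embed a compact connected neighbourhood of $\Sigma$ in its double, and extend $g$ smoothly. Apply removability with a function $\kappa$ that vanishes near $\Sigma$. Glue the approximating metrics to $g$ with a fixed cutoff, equal to one near $\Sigma$ and supported where $\kappa=0$. We obtain smooth metrics which converge uniformly to $g$, agree with $g$ outside a fixed compact set, and have $R\ge-o(1)$. The conformal correction of \cite[Section 4]{Miao} turns them into metrics with $R\ge0$ whose masses converge to the mass of $g$.
\end{proof}

\section{Proof of Theorem \ref{t:C}: building the examples}\label{s:ex}

\subsection{Technical tools}

\subsubsection{From local models to flexibility}
An \emph{$(\e,c)$-block} is a continuous metric $b$ on the unit ball $B_1\subset\R^n$, together with a compact set $K_b\subset B_1$, with the following properties: $|b-\delta|\le\e$; $b=\delta$ near $\p B_1$; $b$ is smooth with $R(b)\ge0$ outside $K_b$; and $R(b)\ge c$ on some ball of radius $c$ in $B_1\setminus K_b$.

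\begin{lemma}\label{l:glue}
Let $\G$ be $\Lambda^\alpha$ or $\G_O$. Suppose that for each $\e>0$ there is $c>0$ with this property: for every $N$ there are $(\e,c)$-blocks $b_1,\dots,b_N$ of class $\G$, and disjoint smooth embeddings $\iota_i:\overline{B_1}\to M$, such that $\iota_i(K_{b_i})\subset\Sigma$. Then $\Sigma$ is flexible for $\G$.
\end{lemma}

\begin{proof}
Fix $g_0$, $K$ and a small $\e$. For small $\rho$ take a maximal $4\rho$-separated set $p_1,\dots,p_N$ in $(M,g_0)$. The constants below do not depend on $\rho$.

In normal coordinates at $p_i$ we have $g_0=\delta+O(|X|^2)$. A cutoff in $B(p_i,2\rho)$ therefore makes $g_0$ Euclidean on $B(p_i,\rho)$, changes it by $O(\rho^2)$, and keeps $R\ge-K_0$ for a fixed $K_0>0$. Replace the metric on $B(p_i,\rho)$ by $\rho^2b_i$, and call the result $g_1$. Choose the orientations of the normal coordinates to match those of the $\iota_i$. The disc theorem \cite{Pal} then gives a diffeomorphism $\Theta$ with $\Theta(\iota_i(X))=\exp_{p_i}(\rho X)$ for all $i$. So $g_1$ is smooth with $R\ge-K_0$ outside a compact subset of $\Theta(\Sigma)$. Moreover $R(g_1)\ge c\rho^{-2}$ on a ball $B_i'\subset B(p_i,\rho)$ of radius $c\rho$.

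Partition $M$ into cells $M_i$ with $B(p_i,2\rho)\subset M_i\subset B(p_i,4\rho)$. Choose smooth functions $0\le w_i\le C$, supported in $B_i'$, such that $w=2K+2K_0-\sum w_i$ has zero $g_1$-integral on each cell. Let $u$ be the weak solution of $-a_n\Delta_{g_1}u=w$ with mean value one. The balls $B(p_i,4\rho)$ have bounded overlap, so the Poincar\'e inequality on them gives $|\int wu|\le C\rho\|\nabla u\|_2$. Hence $\|\nabla u\|_2\le C\rho$. The De Giorgi--Nash estimate bounds a H\"older norm of $u$ uniformly, so $u\to1$ uniformly as $\rho\to0$.

For small $\rho$ we thus have $w+R(g_1)u\ge2K$ outside $\Theta(\Sigma)$, both in and out of the balls $B_i'$. By \eqref{conf}, the metric $g=u^{4/(n-2)}g_1$ has $R\ge K$ there, and $|g-g_0|\le C(n)\e$. If $\G=\G_O$, then $g\in\G$ because $u$ is H\"older continuous. If $\G=\Lambda^\alpha$, Schauder theory gives $u\in C^{1,\alpha'}$ for all $\alpha'<\min\{\alpha,1\}$, and again $g\in\G$.
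\end{proof}

\subsubsection{One twist}
From now on $r=|x|$, $\tau=\log(1/r)$, and $\nabla$ is Euclidean. Given $\beta>0$, we say that a smooth symmetric matrix field $k$ on $\R^n$ is \emph{$(A,s)$-controlled} if
\[
s|\nabla_xk|\le A\beta,\qquad s|\nabla_yk|\le A\beta(\beta+r/s)\qquad\text{on }\{r\le s\}.
\]
It is then also $(\theta A,\theta s)$-controlled for every $\theta\le1$. The next lemma is an ambient version of Nash's twist \cite{Nash}, with the coefficients mollified as in \cite{CDS}.

\begin{lemma}\label{l:twist}
There is $C_0=C_0(n)\ge1$ with the following property. Let $0<\beta\le\e\le1/C_0$, let $k$ be $(\e^2,s)$-controlled with $|k|\le\beta^2$ on $P$, and let $\xi\in\R^{n-2}$ be a unit vector. Let $\lambda>0$ and $c$ be smooth functions of $y$ with
\[
0\le c\le\beta^2,\qquad s|\nabla c|\le\e^2\beta^2,\qquad s|\nabla\log\lambda|\le\beta^2 .
\]
Then there is a diffeomorphism $\Psi$ of $\R^n$, equal to the identity on $\{r\ge s\}$, such that $\Psi^*(\lambda^2(\delta+k))=\lambda^2(\delta+k')$, where $k'$ is $(C_0,s)$-controlled and
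\begin{equation}\label{gain}
|k'-k^{yy}-c\,\xi\otimes\xi|\le C_0\e\beta^2\qquad\text{on }P .
\end{equation}
If $k$ and $c$ vanish for $y$ outside a closed set $Z$, then $k'=0$ where $\dist(y,Z)>s$.
\end{lemma}

\begin{proof}
By scaling assume $s=1$. Let $a(y)$ and $\bar k(y)$ be the mollifications of $\sqrt c$ and $k(0,\cdot)$ with a fixed kernel supported in the unit ball. Then
\[
|a-\sqrt c|+|\nabla a|\le C\e\beta,\qquad|\bar k-k(0,\cdot)|\le\e^2\beta^2,\qquad\|a\|_{C^4}\le C\beta,\qquad\|\bar k\|_{C^3}\le C\beta^2 .
\]
Put $v(y)=a(y)\big(\cos(\xi\cdot y),\sin(\xi\cdot y)\big)$, $S_1=-\frac12(\bar k^{xx}+Dv\,Dv^T)$ and $S_2=-\bar k^{yx}$. With a fixed $\chi\in C_c^\infty(\{|x|<1\})$ equal to one near $0$, define
\[
\Psi(x,y)=(x,y)+\chi(x)\big(v+S_1x,\ -Dv^Tx+S_2x\big).
\]
Then $\|\Psi-\mathrm{id}\|_{C^3}\le C\beta$. So $\Psi$ is a diffeomorphism, and it preserves $\{r\le1\}$. It is the identity where $\dist(y,Z)>1$, which gives the last assertion. On $P$,
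\[
D\Psi=I+J+S,\qquad J=\begin{pmatrix}0&Dv\\-Dv^T&0\end{pmatrix},\qquad S=\begin{pmatrix}S_1&0\\S_2&0\end{pmatrix}.
\]
Let $p=D\Psi^TD\Psi-I$ and $\nu=(\lambda\circ\Psi)/\lambda$, so that
\begin{equation}\label{kprime}
I+k'=\nu^2\big(I+p+D\Psi^T(k\circ\Psi)D\Psi\big),\qquad|\log\nu|\le C\beta^3,\quad|\nabla\log\nu|\le C\beta^2 .
\end{equation}
On $P$ we have $|k\circ\Psi-k|\le\e^2\beta^2$. As $J$ is antisymmetric, on $P$
\[
k'=k+J^TJ+S+S^T+O(\e\beta^2)=k^{yy}+Dv^TDv+O(\e\beta^2).
\]
Since $Dv^TDv=a^2\xi\otimes\xi+\nabla a\otimes\nabla a$, this is \eqref{gain}.

It remains to bound the derivatives on $\{r\le1\}$. We have $\|p\|_{C^2}\le C\beta$. On $P$ we have $|\nabla_yp|\le C\beta^2$, again because $J+J^T=0$. Hence $|\nabla_yp|\le C\beta(\beta+r)$. Next, $|k\circ\Psi|+|\nabla(k\circ\Psi)|\le C\beta$. The $x$-component of $\Psi$ has length at most $r+C\beta$ and has $y$-derivative $O(\beta)$, so $|\nabla_y(k\circ\Psi)|\le C\beta(\beta+r)$. Finally $|D^2\Psi|\,|k\circ\Psi|\le C\beta^2$. Differentiating \eqref{kprime} now shows that $k'$ is $(C_0,1)$-controlled.
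\end{proof}

\subsubsection{A flat metric with logarithmic stretching}
Let $\tau_0$ be a large parameter. In the rest of this section the constants $C$ do not depend on $\tau_0$. Fix a smooth convex function $\vartheta$ with $\vartheta(s)=0$ for $s\le-1$, $\vartheta(s)=s$ for $s\ge1$, and $\vartheta''>0$ in between. For $|y|<1$ define
\[
T(y)=\tau_0+\frac1{1-|y|^2},\qquad w(\tau,y)=1+\frac{\vartheta(\tau-T(y))}{T(y)} .
\]
For $|y|\ge1$ set $T=+\infty$ and $w=1$. The function $w$ is smooth. It equals $1$ for $\tau\le T-1$ and $\tau/T$ for $\tau\ge T+1$. In particular $w=1$ outside
\[
U=\{r\le e^{-\tau_0},\ |y|\le1\}.
\]
We have $T+\vartheta(\tau-T)\ge\tau$, and $T\le\tau+1$ wherever $w\ne1$. Hence, for $\tau\ge\tau_0$,
\begin{equation}\label{west}
0\le\frac{w_\tau}w\le\frac1\tau,\qquad0\le\frac{w_{\tau\tau}}w\le\frac C\tau,\qquad|\nabla_yw|+|\nabla_y^2w|+|\nabla_yw_\tau|\le C\tau^4 .
\end{equation}

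\begin{proposition}\label{p:flat}
For large $\tau_0$ there is a smooth flat metric on $\R^n\setminus D$ of the form $\hat g=w^{4/(n-2)}(\delta+k)$, where $k=0$ outside $U$ and
\[
|k|+r|\nabla k|\le C\tau^{-1/2}\qquad\text{on }U\setminus D .
\]
\end{proposition}

\begin{proof}
\textbf{Step one:} \textit{The parameters.}
Let $N=(n-1)(n-2)/2$. Choose unit vectors $\xi_1,\dots,\xi_N\in\R^{n-2}$ and linear forms $L_i$ such that $S=\sum L_i(S)\,\xi_i\otimes\xi_i$ for all symmetric matrices $S$, and $L_i(I)>0$. To get them, take any basis of the form $\xi_i\otimes\xi_i$, change variables linearly so that its sum becomes $I$, and normalize.

We shall fix, in this order and depending only on $n$, a large $C_1$ and small numbers $\eta,\e,\theta$. We require $\theta\le1/2$ and $\ell:=N\log(1/\theta)\ge6$. After that $\tau_0$ is taken large. Put
\[
\tau_j=\tau_0+j\ell,\qquad s_j=e^{-\tau_j},\qquad\beta_j^2=C_1\ell/\tau_j,\qquad\lambda_j(y)=w(\tau_j,y)^{\frac2{n-2}} .
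\]
Thus $s_{j+1}=\theta^Ns_j$ and $\beta_j^2\le2\beta_{j+1}^2$. We construct smooth flat metrics $\hat g_j=\lambda_j^2(\delta+k_j)$ on $\R^n$ such that
\begin{equation}\label{ind}
k_j\text{ is $(2C_0,s_j)$-controlled with }\beta=\beta_j,\qquad|k_j|\le\eta\beta_j^2\ \text{ on }P,\qquad k_j=0\ \text{ where }T\ge\tau_j+2 .
\end{equation}
We start with $\hat g_0=\delta$ and $k_0=0$.

\smallskip\noindent\textbf{Step two:} \textit{The induction.}
Assume \eqref{ind}, and write $\beta=\beta_j$ and $d=1-\lambda_j^2/\lambda_{j+1}^2$. Integrate $w_\tau/w$ from $\tau_j$ to $\tau_{j+1}$, recalling that it equals $1/\tau$ for $\tau\ge T+1$. For large $\tau_0$ this gives
\[
0\le d\le\frac{4\beta^2}{C_1}\ \text{ everywhere},\qquad d\ge\frac{\beta^2}{nC_1}\ \text{ where }T\le\tau_j+2 .
\]
By \eqref{west} we also have $s_j(|\nabla d|+|\nabla\log\lambda_{j+1}|)\le\beta^3$. Now
\[
\hat g_j=\lambda_{j+1}^2(\delta+k^{(0)}),\qquad k^{(0)}=-d\,\delta+(1-d)k_j .
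\]
Define $c_i(y)=-L_i\big((k^{(0)})^{yy}(0,y)\big)$. Choose $C_1$ large, and then $\eta$ small, so that
\[
c_i\ge0,\qquad|k^{(0)}|+\sum_ic_i\le\beta^2/2\quad\text{on }P .
\]
The first inequality can be arranged because the lower bound on $d$ holds wherever $k_j\ne0$. For some $C_2=C_2(n)\ge C_0$, the field $k^{(0)}$ is $(C_2,s_j)$-controlled and $s_j|\nabla c_i|\le C_2\beta^2$. Choose $\e$ and $\theta$ with $NC_0\e\le\eta/2$ and $C_2\theta\le\e^2$, and $\tau_0$ so large that $\beta_0\le\e$.

For $i=1,\dots,N$ apply Lemma \ref{l:twist} to $k^{(i-1)}$, with $s=\theta^is_j$, $\lambda=\lambda_{j+1}$, $c=c_i$ and $\xi=\xi_i$. Call the result $k^{(i)}$. Each $k^{(i-1)}$ is $(C_2,\theta^{i-1}s_j)$-controlled, hence $(\e^2,\theta^is_j)$-controlled. By \eqref{gain},
\[
\Big|k^{(i)}-(k^{(0)})^{yy}-\sum_{l\le i}c_l\,\xi_l\otimes\xi_l\Big|\le iC_0\e\beta^2\le\frac\eta2\beta^2\qquad\text{on }P .
\]
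So $|k^{(i)}|\le\beta^2$ on $P$, and the lemma applies at every step. For $i=N$ the same inequality reads $|k^{(N)}|\le\eta\beta_j^2/2\le\eta\beta_{j+1}^2$.

The data $k^{(0)}$ and $c_i$ vanish where $T\ge\tau_{j+1}+1$. The $N$ steps enlarge their support in $y$ by at most $s_j$, and over this distance $T$ increases by less than $1$. Thus $k_{j+1}=k^{(N)}$ satisfies \eqref{ind}. The metric $\hat g_{j+1}$ is a pullback of $\hat g_j$, so it is flat.

\smallskip\noindent\textbf{Step three:} \textit{The limit.}
Each point outside $D$ has a neighbourhood on which the metric is changed only finitely many times. So the limit $\hat g$ is smooth and flat on $\R^n\setminus D$, and it equals $\delta$ outside $U$. On $\{\theta^{i+1}s_j\le r\le\theta^is_j\}$, with $1\le i\le N$, it equals $\lambda_{j+1}^2(\delta+k^{(i)})$. There $|k^{(i)}|+r|\nabla k^{(i)}|\le C\beta_j\le C\tau^{-1/2}$. Also $|\tau-\tau_{j+1}|\le\ell$, so by \eqref{west} the function $\log(\lambda_{j+1}w^{-2/(n-2)})$, and $r$ times its gradient, are $O(1/\tau)$. The same holds with $\lambda_0=1$ on $\{\theta s_0\le r\le s_0\}$, where $\hat g=\delta$. The estimate on $k$ follows.
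\end{proof}

\subsubsection{A potential estimate}
Let $\tau_*=\max\{\tau,\tau_0\}$ and $m(r)=r^{-1}\tau_*^{-3/2}$. For a vector field $Y$ on $\R^n\setminus P$, let $\|Y\|$ be the least constant such that
\[
|Y(X)|+r^{1/2}[Y]_{C^{0,1/2}(B(X,r/2))}\le\|Y\|\,m(r)\qquad\text{for all }X\notin P .
\]
For functions put $\|\psi\|_*=\|\nabla\psi\|+\tau_0^{1/2}\sup|\psi|$. Let $\Gamma$ be the fundamental solution of $-\Delta$, and let
\[
\pi_0(\tau)=\tau^{-5/2}+\tau_0^{-3/2}\mathbf 1_{\{\tau\le\tau_0+3\}} .
\]

\begin{lemma}\label{l:pot}
Let $Y$ and $q$ be supported in $U$, with $\|Y\|\le1$ and $|q|\le\pi_0(\tau)/r^2$. Then $\psi=\Gamma*(\dive\,Y+q)$ satisfies $\|\psi\|_*\le C$.
\end{lemma}

\begin{proof}
Fix $X\notin P$. Split $Y$ and $q$ with a cutoff equal to one on $B(X,2r/3)$ and supported in $B(X,3r/4)$. Since $r|q|\le Cm(r)$ on this ball, the rescaled Schauder estimates for the Newtonian potential give the required gradient bounds for the inner part.

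The potential of the outer part is harmonic in $B(X,2r/3)$, so it is enough to bound its gradient on $B(X,3r/5)$. The distance from this ball to a point $X'=(x',y')\notin B(X,2r/3)$ is at least $C^{-1}(r+r'+|y-y'|)$. Integrating the kernels $\nabla^2\Gamma$ and $\nabla\Gamma$ first in $y'$, we bound the gradient by
\[
C\int_0^{e^{-\tau_0}}\Big(\frac{(\tau')^{-3/2}}{(r+r')^2}+\frac{\pi_0(\tau')}{r'(r+r')}\Big)\d r' .
\]
For $\tau'\ge\tau_0\ge3$ we have $(\tau')^{-3/2}\le\tau_*^{-3/2}\max\{1,(r'/r)^{1/2}\}$ and $\pi_0(\tau')\le C(\tau')^{-3/2}$. So the first term, and the part $r'>r$ of the second, are at most $Cm(r)$. The remaining part is at most $Cr^{-1}\int_{\tau_*}^\infty\pi_0\le Cm(r)$. Hence $\|\nabla\psi\|\le C$.

For $r\ge1$ we have $|\psi|\le C\int(|Y|+|q|)\le C\tau_0^{-3/2}$. Since $\int_0^1m(r)\,\d r=3\tau_0^{-1/2}$, radial integration gives $|\psi|\le C\tau_0^{-1/2}$ everywhere.
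\end{proof}

\subsection{The construction of the examples}

\begin{proof}[Proof of Theorem \ref{t:C}]
\textbf{The H\"older case.}
Let $s=n-2+\alpha$, and work in a chart in which $\Sigma$ has positive $\H^s$ measure. By \cite[2.10.19]{Fed}, at $\H^s$-almost every $X\in\Sigma$ there are arbitrarily small radii $\rho$ with $\H^s_\infty(\Sigma\cap\overline B(X,\rho))\ge c_1\rho^s$, where $c_1=c_1(s)>0$. Given $N$, choose $N$ such balls for which the balls $\overline B(X,100\rho)$ are disjoint, and rescale the latter to $\overline{B_1}$. By Frostman's lemma \cite[Theorem 8.8]{Mat}, the rescaled copy of $\Sigma$ in $\overline{B_{1/100}}$ carries a measure $\nu$ with $\nu(B(X,\rho))\le\rho^s$ for all balls, and with total mass at least $c_2(n,s)>0$.

Let $\Gamma_0\ge0$ be a smooth convex function of $|X|^{2-n}$. We choose it equal to $|X|^{2-n}$ minus a constant for $|X|\le1/8$, equal to zero for $|X|\ge1/2$, and with $\Delta\Gamma_0>0$ in between. Then $\Gamma_0*\nu$ is continuous and bounded by $C(n,\alpha)$. Its second difference with increment $Z$ is at most
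\[
C\sup_{X''}\int_{B(X'',3|Z|)}|X''-X'|^{2-n}\d\nu(X')+C|Z|^2\int_{|X-X'|>2|Z|}|X-X'|^{-n}\d\nu(X')\le C|Z|^\alpha .
\]
Outside the support of $\nu$ we have $\Delta(\Gamma_0*\nu)\ge0$. On $\{1/5\le|X|\le1/3\}$ this Laplacian is bounded below by a positive constant depending only on $n$ and $\alpha$. By \eqref{conf}, for small $\eta=\eta(\e)$ the metric $(1-\eta\,\Gamma_0*\nu)^{4/(n-2)}\delta$ is an $(\e,c)$-block of class $\Lambda^\alpha$, with $c$ independent of $N$. Lemma \ref{l:glue} proves (i).

\medskip
\textbf{The metric of negative mass.}
Let $\tilde g=\delta+k$, with $k$ as in Proposition \ref{p:flat}, and set $k=0$ on $D$. The bounds on $k$ and $r\nabla k$ show that $\tilde g$ has modulus of continuity $O(|\log\rho|^{-1/2})$. Write $\sqrt{\det\tilde g}\,\tilde g^{-1}=I+B$. Then $B$ is supported in $U$, and $|B|+r|\nabla B|\le C\tau^{-1/2}$.

\smallskip\noindent\textbf{Step one:} \textit{The curvature of $\tilde g$.}
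Since $w^{4/(n-2)}\tilde g$ is flat, \eqref{conf} gives on $\R^n\setminus D$
\begin{equation}\label{split}
a_n^{-1}\sqrt{\det\tilde g}\;R(\tilde g)=\frac{\dive((I+B)\nabla w)}w=V+\dive\,F+q,
\end{equation}
where
\[
V=\frac{w_{\tau\tau}}{r^2w}\ge0,\qquad F=B\nabla\log w,\qquad q=\frac{\Delta_yw}w+F\cdot\nabla\log w .
\]
All three are supported in $U$. By \eqref{west}, $r|\nabla\log w|+r^2|\nabla^2\log w|\le C/\tau$. Hence
\[
\|F\|\le C,\qquad|q|\le C\tau^{-5/2}r^{-2}.
\]
We shall remove $F$ and $q$ by a conformal change, and spend a part of $V$ to make the mass negative. Fix a nonzero smooth function $0\le\chi(y)\le1$ supported in $\{|y|<1/2\}$. For a constant $H\ge1$ to be chosen, put $V_0=H\tau_0^{-1/2}\chi V$. On the support of $V_0$ we have $\tau_0\le\tau\le\tau_0+3$ and $1\le w\le2$. Therefore
\begin{equation}\label{V0}
0\le V_0\le CH\pi_0(\tau)/r^2,\qquad\int V_0\ge C^{-1}H\tau_0^{-3/2}.
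\end{equation}

\smallskip\noindent\textbf{Step two:} \textit{The conformal factor.}
Consider the equation
\begin{equation}\label{fix}
\psi=\Gamma*\Big(\dive\big(B\nabla\psi-(1+\psi)F\big)+F\cdot\nabla\psi-(1+\psi)q-V_0\Big).
\end{equation}
The terms that are linear in $\psi$ satisfy
\[
\|B\nabla\psi\|+\|\psi F\|\le C\tau_0^{-1/2}\|\psi\|_*,\qquad|F\cdot\nabla\psi|+|\psi q|\le C\tau_0^{-1/2}\|\psi\|_*\,\tau^{-5/2}r^{-2}.
\]
By Lemma \ref{l:pot}, for large $\tau_0$ the right side of \eqref{fix} is a contraction in the norm $\|\cdot\|_*$. Its fixed point satisfies $\|\psi\|_*\le CH$. Let $\varphi=1+\psi$. Then $|\varphi-1|\le CH\tau_0^{-1/2}\le1/2$ once $\tau_0$ is large compared with $H$. Equation \eqref{fix} gives
\begin{equation}\label{phieq}
-\dive((I+B)\nabla\varphi)+(\dive\,F+q)\varphi=-V_0\qquad\text{on }\R^n\setminus D .
\end{equation}
So $\varphi$ is smooth outside $D$ and harmonic outside $U$.

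Two points at a small distance $\rho$ can be joined by two radial segments of length $\rho$ and a path of length $O(\rho)$ in $\{r\ge\rho\}$. We have $|\nabla\varphi|\le CHm(r)$, where $m$ is decreasing and $\int_0^\rho m=2|\log\rho|^{-1/2}$. So $\varphi$ extends to $\R^n$ with modulus $O(|\log\rho|^{-1/2})$.

Set $g=\varphi^{4/(n-2)}\tilde g$. This metric has the required modulus, and $|g-\delta|\le CH\tau_0^{-1/2}$. By \eqref{conf}, \eqref{split} and \eqref{phieq}, $R(g)$ is a positive multiple of $\varphi V-V_0$. If $H\tau_0^{-1/2}\le1/4$, then $\varphi V-V_0\ge V/4$. Hence $R(g)\ge0$ outside $D$, and $R(g)>0$ somewhere.

\smallskip\noindent\textbf{Step three:} \textit{The mass.}
By \eqref{fix}, $\varphi=1+\mathfrak m\,\Gamma(X)+O(|X|^{1-n})$ at infinity, and the mass of $g$ is a positive multiple of $\mathfrak m$. Using \eqref{V0} and $\varphi\le2$,
\[
\mathfrak m=\int\big(F\cdot\nabla\psi-\varphi q-V_0\big)\le CH\tau_0^{-2}+C\tau_0^{-3/2}-C^{-1}H\tau_0^{-3/2},
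\]
with $C$ independent of $H$. We fix $H$ large and then take $\tau_0$ large. This gives $\mathfrak m<0$ and $|g-\delta|\le\e$, which proves (ii).

\medskip
\textbf{Flexibility in codimension two.}
We flatten the end of $g$ by Lohkamp's argument \cite{Loh}. Since $\mathfrak m<0$, there is a large ball containing $U$ on whose boundary $\max\varphi=1-3\eta$ with $\eta>0$. Let $\zeta_0$ be smooth, concave and nondecreasing, with $\zeta_0(s)=s$ for $s\le1-2\eta$ and $\zeta_0$ constant for $s\ge1-\eta$. Outside the ball replace $\varphi$ by $\zeta_0(\varphi)$. This function is superharmonic there, equal to $\varphi$ near the boundary sphere, and constant near infinity. After multiplying the metric by a constant close to one and rescaling, we obtain a $(C\e,c)$-block $b$ of class $\G_O$, with $K_b\subset P$ and some $c>0$.

If $\Sigma$ contains a smooth $(n-2)$-disc, there are arbitrarily many disjoint embeddings $\iota_i$ with $\iota_i(B_1\cap P)\subset\Sigma$. Lemma \ref{l:glue}, applied with $b_i=b$, proves (iii).
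\end{proof}

\section{Appendix}

\subsection*{Proof of Lemma \ref{l:decay}}
Fix a small $r$, let $\bar g$ be as in \eqref{adm}, and put $z=g(t)-\bar g$ for $t\le r^2$. Then $|z|$ is uniformly small, because $g(t)\to g$ and $\omega(0^+)=0$. By \eqref{flow2} and \eqref{adm},
\[
(\p_t-L)|z|^2\le-|\nabla z|^2+C|z|\big(|\nabla z|^2+r^{-2}\omega(r)\big)\le r^{-2}\big(|z|^2+C\omega(r)^2\big).
\]
The function $|z|^2$ is continuous up to $t=0$, where it is at most $C\omega(r)^2$. The maximum principle gives $|z|\le C\omega(r)$ for $t\le r^2$.

For $r^2/2\le t\le r^2$, regard \eqref{flow2} as a linear system $\p_tz-Lz=b*\nabla z+c$, with
\[
b=g^{-1}*g^{-1}*(\nabla g+\nabla\bar g),\qquad c=L\bar g+g^{-1}*g*\mathrm{Rm}(h)+g^{-1}*g^{-1}*\nabla\bar g*\nabla\bar g .
\]
Rescale parabolically by $r$. The bounds $|\nabla^lg(t)|\le C_lt^{-l/2}$ and \eqref{adm} show that the rescaled coefficients have bounded Lipschitz norms, and that the rescaled source has Lipschitz norm at most $C\omega(r)$. The interior Schauder estimates give $r|\nabla z|+r^2|\nabla^2z|\le C\omega(r)$ at $t=r^2$. Together with the bounds on $\bar g$, this proves the estimates on $\nabla g(t)$ and $\nabla^2g(t)$. Those on $\p_tg$ and $\mathrm{Rm}$ follow from \eqref{flow2} and $\omega(r)\ge r^2$. \qed

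\begin{thebibliography}{99}
\bibitem{Bam} R. Bamler, \emph{A Ricci flow proof of a result by Gromov on lower bounds for scalar curvature}, Math. Res. Lett. 23 (2016).
\bibitem{BZ} Y. Bi, J. Zhu, \emph{Positive scalar curvature obstructions via singular dimension descent}, arXiv:2606.20528.
\bibitem{BW} S. Brendle, Y. Wang, \emph{A dimension descent scheme for the positive mass theorem in arbitrary dimension}, arXiv:2604.08473.
\bibitem{BG} P. Burkhardt-Guim, \emph{Smoothing $L^\infty$ Riemannian metrics with nonnegative scalar curvature outside of a singular set}, arXiv:2406.04564.
\bibitem{Car} L. Carleson, \emph{Removable singularities of continuous harmonic functions in $\R^m$}, Math. Scand. 12 (1963).
\bibitem{CC} M. Caroccia, S. Ciani, \emph{Dimensional lower bounds for contact surfaces of Cheeger sets}, arXiv:2005.06439.
\bibitem{CDS} S. Conti, C. De Lellis, L. Sz\'ekelyhidi Jr., \emph{$h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings}, Abel Symp. 7 (2012).
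\bibitem{DT} G. David, T. Toro, \emph{Reifenberg flat metric spaces, snowballs, and embeddings}, Math. Ann. 315 (1999).
\bibitem{Fed} H. Federer, \emph{Geometric measure theory}, Springer, 1969.
\bibitem{Gro} M. Gromov, \emph{Dirac and Plateau billiards in domains with corners}, Cent. Eur. J. Math. 12 (2014).
\bibitem{GL} M. Gromov, H. B. Lawson, \emph{Spin and scalar curvature in the presence of a fundamental group I}, Ann. of Math. 111 (1980).
\bibitem{JSZ1} W. Jiang, W. Sheng, H. Zhang, \emph{Removable singularity of positive mass theorem with continuous metrics}, arXiv:2012.14041.
\bibitem{JSZ2} W. Jiang, W. Sheng, H. Zhang, \emph{Weak scalar curvature lower bounds along Ricci flow}, arXiv:2110.12157.
\bibitem{KW} J. Kazdan, F. Warner, \emph{Prescribing curvatures}, Proc. Sympos. Pure Math. 27 (1975).
\bibitem{KWW} M. Khuri, J. Wang, J. Wang, \emph{Riemannian positive mass theorem in all dimensions in the presence of low-codimension singularities}, arXiv:2606.23529.
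\bibitem{LLS} M.-C. Lee, F. Litzinger, M. Simon, \emph{Spaces with distributional scalar curvature bounded from below: optimal regularity and positive mass}, arXiv:2606.23272.
\bibitem{LT} M.-C. Lee, L.-F. Tam, \emph{Continuous metrics and a conjecture of Schoen}, arXiv:2111.05582.
\bibitem{LM} C. Li, C. Mantoulidis, \emph{Positive scalar curvature with skeleton singularities}, Math. Ann. 374 (2019).
\bibitem{Loh} J. Lohkamp, \emph{Scalar curvature and hammocks}, Math. Ann. 313 (1999).
\bibitem{Mat} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge Univ. Press, 1995.
\bibitem{Miao} P. Miao, \emph{Positive mass theorem on manifolds admitting corners along a hypersurface}, Adv. Theor. Math. Phys. 6 (2002).
\bibitem{Nash} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. 60 (1954).
\bibitem{Pal} R. Palais, \emph{Extending diffeomorphisms}, Proc. Amer. Math. Soc. 11 (1960).
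\bibitem{Pon} A. Ponce, \emph{Singularities of the divergence of continuous vector fields and uniform Hausdorff estimates}, Indiana Univ. Math. J. 62 (2013).
\bibitem{SY} R. Schoen, S.-T. Yau, \emph{On the proof of the positive mass conjecture in general relativity}, Comm. Math. Phys. 65 (1979).
\bibitem{Shi} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. 30 (1989).
\bibitem{ST} Y. Shi, L.-F. Tam, \emph{Scalar curvature and singular metrics}, Pacific J. Math. 293 (2018).
\bibitem{Sim} M. Simon, \emph{Deformation of $C^0$ Riemannian metrics in the direction of their Ricci curvature}, Comm. Anal. Geom. 10 (2002).
\bibitem{WWX} J. Wang, J. Wang, Z. Xie, \emph{$L^\infty$-metrics on tori and Schoen's conjecture}, arXiv:2606.21325.
\bibitem{Wit} E. Witten, \emph{A new proof of the positive energy theorem}, Comm. Math. Phys. 80 (1981).
\end{thebibliography}

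\end{document}
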